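# A Finiteness Criterion for Linear Extension of $C^\infty$ Functions

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper gives a necessary and sufficient condition for the existence of a continuous linear operator extending $C^\infty$ functions from a compact set $K\subset\mathbb R^n$. The condition examines boundedly many points of $K$ at a time. It rests on the finiteness principle for shape fields of Fefferman, Israel and Luli [FIL]. We also disprove a conjecture of Frerick, Jordá and Wengenroth [FJW] and answer their question on unions.

We begin with some definitions. Write $\|F\|_k$ for the largest of the sup norms of $\partial^\alpha F$, $|\alpha|\le k$. Let $I_K$ be the ideal of smooth functions vanishing on $K$. The restriction spaces $C^m(K)$ and $C^\infty(K)=C^\infty(\mathbb R^n)/I_K$ carry their quotient topologies. The Fréchet space
$$C^{(\infty)}(K)=\bigcap_m C^m(K)$$
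equals $C^\infty(K)$ when $n=1$ (Merrien [Me]), but can be larger when $n\ge2$ (Pawłucki [P]).

The set $K$ has the *smooth extension property* if there is a continuous linear $T:C^\infty(K)\to C^\infty(\mathbb R^n)$ with $Tf=f$ on $K$. Equivalently, $I_K$ is complemented.

For finite $m$, every $K$ admits a bounded linear extension operator (Fefferman [F2]). For $m=\infty$ this fails, and the problem is to say which sets admit one. For the ideal of functions *flat* on $K$, the question goes back to Mityagin [Mi], and criteria were found by Tidten [T] and Frerick [Fr]. For $I_K$, operators are known for semicoherent subanalytic sets (Bierstone–Milman [BM], following Bierstone–Schwarz [BS]) and for certain sequences and fans (Fefferman–Ricci [FR], Vogt [V]). The paper [FJW] gives sufficient conditions and necessary conditions on the line, and regards a characterization for general sets as far out of reach.

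Much of this work uses two properties of a Fréchet space with increasing seminorms $\|\cdot\|_j$.

- **($\Omega$)** For each $m$ there is $k$ such that for each $l$ there are $s,C$ as follows. If $\|F\|_k\le1$ and $0<\epsilon\le1$, then some $G$ in the space satisfies $\|F-G\|_m\le\epsilon$ and $\|G\|_l\le C\epsilon^{-s}$.
- **(DN)** There are $p$ and $\vartheta\in(0,1)$ such that for each $j$ there are $k,C$ with $\|F\|_j\le C\|F\|_p^{1-\vartheta}\|F\|_k^{\vartheta}$ for all $F$.

By iteration, (DN) then holds for every $\vartheta\in(0,1)$ with the same $p$.

**Theorem 1** (Vogt–Wagner; see [MV, Chapters 29–31]). *A closed subspace $I$ of $C^\infty(\mathbb R^n/\mathbb Z^n)$ is complemented if and only if $I$ has ($\Omega$) and the quotient by $I$ has (DN).*

Property ($\Omega$) is automatic for ideals of flat functions, and for all closed ideals on the line [FJW, Theorem 2.1]. Conjecture 2.3 of [FJW] asserts that $I_K$ always has ($\Omega$), so that (DN) alone would decide the problem.

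Both properties quantify over all smooth functions. We replace them by statements about numerical differentiation.

A *differential functional of order $\le m$ at $x$* has the form
$$\lambda F=\sum_{|\alpha|\le m}a_\alpha\partial^\alpha F(x),\qquad\text{and we set}\quad|\lambda|=\Big(\sum a_\alpha^2\Big)^{1/2}.$$
For a finite sum $u$ of such functionals, let
$$\|u\|_k^*=\sup\{|uF|:F\in C^\infty,\ \|F\|_k\le1\}.$$
If the orders are less than $k$, Whitney's extension theorem gives $\|u\|_k^*$, up to a constant factor, as the value of a finite linear program.

We consider two kinds of *formulas with $N$ nodes* $y_1,\dots,y_N\in K$.

- A *value formula* is $\nu F=\sum_i c_iF(y_i)$.
- If $I$ is a closed ideal with zero set $K$, an *$I$-formula* is $\nu=\sum_i\nu_i$, where $\nu_i$ is a differential functional at $y_i$ that annihilates $I$.

Fix one of the two kinds. For $\lambda$ of order less than $k$ at a point of $K$, define
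$$e_k(\lambda)=\inf\{\|\lambda-\nu\|_k^*:\ \nu\text{ a formula of order}<k\text{ with at most }N_k\text{ nodes}\}.$$
The integer $N_k$ depends only on $k,n$ and is fixed in Lemma 3. In the next two conditions, $\lambda$ ranges over the functionals of order $\le m$ at points of $K$ with $|\lambda|\le1$.

- **(ACC)** For each $m$ there is $k>m$ such that for each $l>m$ there are $\kappa,C>0$ with $e_k(\lambda)\le C\,e_l(\lambda)^\kappa$.
- **(STAB)** There is $p\ge1$ such that for each $m$ there are $k>m$, $N$, $C$ as follows. If $0<\epsilon\le1$ and $e_{m+1}(\lambda)\le\epsilon^2$, then some formula $\nu$ of order $<p$ with at most $N$ nodes satisfies
$$\|\nu\|_p^*\le C/\epsilon,\qquad\|\lambda-\nu\|_k^*\le C\epsilon.$$

The first condition says that a derivative which can be computed accurately for very smooth functions can be computed accurately for moderately smooth ones. The second says that the computation can be made stable.

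**Theorem 2.** *Let $K\subset\mathbb R^n$ be compact.*

**(A) IDEALS.** *A closed ideal $I\subset C^\infty(\mathbb R^n)$ with zero set $K$ is complemented if and only if (ACC) and (STAB) hold for $I$-formulas. Taking $I=I_K$ characterizes the smooth extension property.*

**(B) VALUES.** *There is a continuous linear extension operator $C^{(\infty)}(K)\to C^\infty(\mathbb R^n)$ if and only if (ACC) and (STAB) hold for value formulas.*

The conditions in (B) involve only the positions of points of $K$. They always imply the smooth extension property, and they are necessary for it when $C^\infty(K)=C^{(\infty)}(K)$. Part (A) applies to every $K$, but takes as input the jets of $I_K$ at each point. We do not compute those jets here. Theorem 5 shows that they cannot be ignored.

The condition (ACC) does not follow from (STAB).

**Theorem 3.** *There is a compact $K\subset\mathbb R^2$, consisting of one point and a sequence of disjoint analytic arcs, such that $C^\infty(K)=C^{(\infty)}(K)$ has (DN), while $I_K$ fails ($\Omega$). In particular, Conjecture 2.3 of [FJW] is false, and (DN) does not imply the smooth extension property.*

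The question of unions is raised in [FJW, Section 3].

**Theorem 4.** *The smooth extension property is preserved by finite unions in $\mathbb R$, but not in $\mathbb R^2$.*

**Theorem 5.** *Some compact $K\subset\mathbb R^3$ has the smooth extension property although $C^\infty(K)\ne C^{(\infty)}(K)$.*

We outline the proof of Theorem 2. The jets allowed at the points of $K$ form a shape field. The finiteness principle and Helly's theorem show that $e_k(\lambda)$ is comparable to the largest value of $\lambda$ on the unit ball of the ideal. So (ACC) lets us approximate a member $F$ of the ideal, at any single point $x$, by a much smoother member $G_x$.

These $G_x$ cannot be patched as they stand. An error $\epsilon$ at $x$ costs a norm $\epsilon^{-s}$ with $s$ large. Taylor's theorem then controls $F-G_x$ only on a ball so small that a partition of unity destroys the gain.

We therefore look at the convex set of jets at $x$ of the unit ball of the ideal, and find a wide gap among its principal axes. Along the long axes, $F$ can be matched exactly at moderate cost. Along the short axes, (ACC) shows that $F$ is already negligible. The gap depends on $x$, so we patch over balls of different sizes, taking the largest first.

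The split into long and short directions resembles the use of polynomial bases in [FIL]. Several ingredients come from earlier work. For cosets of ideals, the case we need, the finiteness principle also follows from Fefferman [F1]. Approximating derivatives by boundedly many point evaluations is the idea behind the paratangent bundles of Bierstone, Milman and Pawłucki [BMP]. The localization of (DN) to polynomials follows [Fr], and the Mittag-Leffler argument is used as in [FJW]. The arcs in Theorem 3 recall the example in [P].

# Part I. Ideal Fields and Formulas

## I.1. Notation and Preliminaries

Constants $c,C$ may depend on $n$, on the orders of differentiation involved, and on constants in the hypotheses. They do not depend on points, functionals or small parameters.

We first pass to the torus. After a dilation, $K\subset(-\frac18,\frac18)^n$. Choose a smooth $\chi_0$, supported in $(-\frac34,\frac34)^n$, whose integer translates sum to $1$. The map
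$$F\mapsto\sum_{z\in\mathbb Z^n}(\chi_0F)(\cdot+z)$$
is a continuous projection onto the periodic functions. It is bounded for each $\|\cdot\|_k$, and it does not change $F$ near $K$.

A closed ideal with zero set $K$ contains every function that vanishes near $K$. So restricting to periodic functions changes neither the quotient nor the existence of a continuous linear right inverse to the quotient map. The norms $\|u\|_k^*$ change by bounded factors, which does not affect (ACC) or (STAB). **In Parts I and II, all functions are periodic.**

For $k\ge1$, let $W^k=C^{k-1,1}$, normed by $\|\cdot\|_k$ with essential suprema. Its unit ball is compact in $C^{k-1}$. A standard mollification $F_\tau$, $0<\tau\le1$, satisfies
$$\|F_\tau\|_k\le\|F\|_k,\qquad\|F-F_\tau\|_j\le C\tau\|F\|_{j+1},\qquad\|F_\tau\|_l\le C\tau^{-l}\|F\|_0 .$$
Hence, if $u$ has order less than $k$, then $\|u\|_k^*$ is its norm as a functional on $W^k$.

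Let $\mathcal P_m$ be the space of polynomials of degree $\le m$, and let $J^m_xF\in\mathcal P_m$ be the Taylor polynomial of $F$ at $x$. We write $\odot_x$ for multiplication of jets at $x$. On $\mathcal P_m$ we use the Euclidean norm
$$|P|_x=\Big(\sum_\alpha|\partial^\alpha P(x)|^2\Big)^{1/2},$$
which is dual to $|\lambda|$.

## I.2. Ideal Fields

An *ideal field* on $K$ is a family of ideals $I_m(x)\subset(\mathcal P_m,\odot_x)$, for $m\ge0$ and $x\in K$, such that $J_x^mI_{m+1}(x)\subset I_m(x)$. For $E\subset K$, set
$$X^k(E)=\{F\in W^k:J_x^{k-1}F\in I_{k-1}(x)\text{ for all }x\in E\},\qquad X^k=X^k(K).$$
The $X^k$ decrease, and $I=\bigcap_kX^k$ is a closed ideal of $C^\infty$. The quotient seminorms are
$$q_j(F)=\inf_{G\in I}\|F-G\|_j .$$

A *$k$-formula* is a finite sum of functionals of order $<k$ at nodes $y\in K$, each annihilating $I_{k-1}(y)$. For finite $S$, the $k$-formulas with nodes in $S$ form the annihilator of $X^k(S)$. We define $e_k$, (ACC) and (STAB) for an ideal field by reading "formula of order $<k$" as "$k$-formula".

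The field is *regular* if for each $m$ there is $k(m)>m$ such that $X^{k(m)}$ lies in the $C^m$-closure of $I$. We may take $k(m)$ increasing.

There are two examples.

- The *formal field* of a closed ideal $I$ with zero set $K$ is $I_m(x)=J^m_xI$. Its formulas are the $I$-formulas.
- The *value field* of $K$ is $I_m(x)=\{P:P(x)=0\}$. Its formulas are the value formulas, and its ideal is $I_K$.

**Lemma 1.**

(A) *The formal field of $I$ is regular, and its ideal is $I$.*

(B) *The value field is regular if and only if $C^\infty(K)=C^{(\infty)}(K)$. In that case the two topologies agree.*

**Proof.** Whitney's spectral theorem [Ma, Chapter II] says that $F\in C^m$ lies in the $C^m$-closure of $I$ exactly when $J^m_xF\in J_x^mI$ for all $x$. This gives (A).

Suppose the value field is regular, and let $f\in C^{(\infty)}(K)$. Choose extensions $F_m\in C^{k(m)}$ of $f$. Then $F_{m+1}-F_m\in X^{k(m)}$, so some $G_m\in I_K$ satisfies $\|F_{m+1}-F_m-G_m\|_m\le2^{-m}$. The function
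$$F_1+\sum_{m\ge1}(F_{m+1}-F_m-G_m)$$
lies in every $C^j$ and extends $f$.

Conversely, suppose the two spaces coincide. By the open mapping theorem their topologies agree. So for each $m$ there is $k\ge m$ with $q_m(F)\le C\|F\|_{C^k(K)}$ for smooth $F$. If $F\in X^{k+1}$, then $F_\tau\to F$ in $C^k$ and $F|_K=0$. Hence $q_m(F_\tau)\to0$, and $F$ lies in the $C^m$-closure of $I_K$. ∎

## I.3. Finiteness Principles for Formulas

Let $E\subset\mathbb R^n$ be finite. A *shape field* is a family of convex sets $\Gamma(x,M)\subset\mathcal P_{k-1}$, for $x\in E$ and $M>0$, increasing with $M$. It is *$(C_w,1)$-convex* if
$$Q_1\odot_xQ_1\odot_xP_1+Q_2\odot_xQ_2\odot_xP_2\in\Gamma(x,C_wM)$$
whenever $P_1,P_2\in\Gamma(x,M)$, $Q_1\odot_xQ_1+Q_2\odot_xQ_2=1$, and, for some $0<\delta\le1$,
$$|\partial^\beta(P_1-P_2)(x)|\le M\delta^{k-|\beta|},\qquad|\partial^\beta Q_i(x)|\le\delta^{-|\beta|}\qquad(|\beta|<k).$$

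**Finiteness Principle** ([FIL, Theorem 7]). *There is $k^\#$, depending only on $k,n$, with the following property. Let $\Gamma$ be a $(C_w,1)$-convex shape field on $E$. Suppose that for each $S\subset E$ with $\#S\le k^\#$ there is $F^S\in C^k(\mathbb R^n)$ with $\|F^S\|_k\le M$ and $J_x^{k-1}F^S\in\Gamma(x,M)$ on $S$. Then there is $F\in C^k(\mathbb R^n)$ with $\|F\|_k\le CM$ and $J_x^{k-1}F\in\Gamma(x,CM)$ on $E$. Here $C$ depends only on $k,n,C_w$.*

**Lemma 2.** *Let $E\subset K$ be arbitrary. For $x\in E$, let $H(x)$ be a coset of an ideal of $(\mathcal P_{k-1},\odot_x)$. Suppose that each $S\subset E$ with $\#S\le k^\#$ admits $F^S\in W^k$ with $\|F^S\|_k\le M$ and $J_x^{k-1}F^S\in H(x)$ on $S$. Then some $F\in W^k$ satisfies $\|F\|_k\le CM$ and $J_x^{k-1}F\in H(x)$ on $E$.*

**Proof.** Let $E$ be finite, and set $\Gamma(x,M')=\{P\in H(x):|P|_x\le M'\}$. The combination in the definition of convexity equals
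$$P_1+Q_2\odot_xQ_2\odot_x(P_2-P_1).$$
It lies in $H(x)$ and has norm at most $CM'$. So $\Gamma$ is a $(C,1)$-convex shape field.

Whitney's extension theorem replaces each $F^S$ by a $C^k$ function of norm $\le CM$ with the same $(k-1)$-jets on $S$. We apply the Finiteness Principle and periodize as in Section I.1. The case of general $E$ follows from the compactness of balls of $W^k$ in $C^{k-1}$. ∎

Now fix an ideal field. For $\lambda$ of order $<k$ at $x\in K$, let
$$h_k(\lambda)=\sup\{|\lambda G|:G\in X^k,\ \|G\|_k\le1\}.$$

**Lemma 3.** *With $N_k=(1+\dim\mathcal P_{k-1})\,k^\#$, we have $h_k(\lambda)\le e_k(\lambda)\le Ch_k(\lambda)$.*

**Proof.** The first inequality holds because $k$-formulas annihilate $X^k$.

For the second, suppose $e=e_k(\lambda)>0$. If $\#S\le N_k$, the Hahn–Banach theorem shows that $\lambda$ has norm at least $e$ on $X^k(S)$. Hence the compact convex set
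$$A(S)=\{J_x^{k-1}G:\ G\in X^k(S),\ \|G\|_k\le1,\ \lambda G\ge e/2\}$$
is nonempty. Since $A(S\cup S')\subset A(S)\cap A(S')$, Helly's theorem gives a polynomial $P$ that lies in every $A(S)$ with $\#S\le k^\#$. Taking $S=\{x\}$ shows that $P\in I_{k-1}(x)$.

Apply Lemma 2 with $H(x)=\{P\}$ and $H(y)=I_{k-1}(y)$ for $y\ne x$. We obtain $G\in X^k$ with $\|G\|_k\le C$ and $\lambda G\ge e/2$. ∎

**Lemma 4.** *Let $E\subset K$. Let $\mathcal N$ be the set of $p$-formulas $\nu$ with $\|\nu\|_p^*\le1$ and with at most $k^\#=k^\#(p,n)$ nodes, all in $E$. For $F\in W^p$, put $[F]=\sup_{\nu\in\mathcal N}|\nu F|$. Then some $\tilde F\in W^p$ satisfies $\|\tilde F\|_p\le C[F]$ and $F-\tilde F\in X^p(E)$.*

**Proof.** For $S\subset E$ with $\#S\le k^\#$, the distance from $F$ to $X^p(S)$ is at most $[F]$, by Hahn–Banach. Apply Lemma 2 with $H(y)=J_y^{p-1}F+I_{p-1}(y)$. ∎

## I.4. Patching

**Lemma 5.** *Let $j<l$, $M\ge1$, $a>0$ and $\|F\|_{j+1}\le1$. Let $r:K\to[r_*,\frac1{16}]$ take at most $d$ values, where $r_*>0$. Suppose that for each $x\in K$ there is $G_x\in X^l$ with $\|G_x\|_l\le M$ and*
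$$|\partial^\beta(F-G_x)|\le a\,r(x)^{j-|\beta|}\quad\text{on }B(x,3r(x)),\ |\beta|\le j. \tag{1}$$
*Then some $G\in X^l$ satisfies*
$$\|F-G\|_j\le Ca,\qquad\|G\|_l\le CM\big(r_*^{\,j+1}\min(a,1)\big)^{-l},$$
*with $C$ depending only on $j,l,n,d$.*

**Proof.** For each value $\rho$ of $r$, choose a maximal $\rho$-separated subset of $\{r=\rho\}$. List all the chosen points as $x_1,x_2,\dots$, so that the radii $r_\mu=r(x_\mu)$ are nonincreasing. The closed balls $\bar B(x_\mu,r_\mu)$ cover $K$, and no point lies in more than $C$ of the balls $B(x_\mu,3r_\mu)$.

Take smooth cutoffs $\phi_\mu$, equal to $1$ on $B(x_\mu,2r_\mu)$ and supported in $B(x_\mu,3r_\mu)$, with $|\partial^\beta\phi_\mu|\le Cr_\mu^{-|\beta|}$. Put
$$\theta_\mu=\phi_\mu\prod_{\mu'<\mu}(1-\phi_{\mu'}),\qquad\theta_\infty=\prod_\mu(1-\phi_\mu).$$
These functions sum to $1$, and $\theta_\infty$ vanishes near $K$. Only balls of radius at least $r_\mu$ enter into $\theta_\mu$. Therefore
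$$|\partial^\beta\theta_\mu|\le Cr_\mu^{-|\beta|},\qquad|\partial^\beta\theta_\infty|\le Cr_*^{-|\beta|}.$$

Set $\tau=r_*^{\,j}\min(a,1)$ and $G=\sum_\mu\theta_\mu G_{x_\mu}+\theta_\infty F_\tau$. Then $G\in X^l$, because the fibers are ideals. In
$$F-G=\sum_\mu\theta_\mu(F-G_{x_\mu})+\theta_\infty(F-F_\tau),$$
the sum has $C^j$ norm at most $Ca$, by (1). The last term has $C^j$ norm at most $Cr_*^{-j}\tau\le Ca$. Finally, $\|G\|_l\le Cr_*^{-l}(M+\tau^{-l})$. ∎

# Part II. The Main Lemma

## II.1. Statement of the Main Lemma

**Main Lemma.** *Consider an ideal field on $K$, with ideal $I$.*

(A) *(ACC) holds if and only if the field is regular and $I$ has ($\Omega$).*

(B) *If the field is regular, then (STAB) holds if and only if $C^\infty/I$ has (DN).*

We prove (A) in Section II.2 and (B) in Section II.3.

## II.2. Accuracy

We use the following intermediate property.

- **(AP)** For each $m$ there is $k>m$ such that for each $l>m$ there are $s,C$ as follows. If $F\in X^k$, $\|F\|_k\le1$ and $0<\epsilon\le1$, then some $G\in X^l$ satisfies $\|F-G\|_m\le C\epsilon$ and $\|G\|_l\le C\epsilon^{-s}$.

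**Lemma 6.** *(ACC) is equivalent to (AP).*

**Proof.** If (AP) holds and $|\lambda|\le1$, then
$$h_k(\lambda)\le C\epsilon+C\epsilon^{-s}h_l(\lambda)\qquad(0<\epsilon\le1).$$
Optimizing in $\epsilon$ and using Lemma 3 gives (ACC) with $\kappa=1/(s+1)$.

Now assume (ACC), and let $m,k,l,\kappa$ be as in that condition. Let $F\in X^k$ with $\|F\|_k\le1$. We may assume $\epsilon\le\frac14$, since otherwise $G=0$ will do. Put $D=\dim\mathcal P_m$, fix $L\ge2$ with $L\kappa\ge2m+1$, and set
$$\eta_i=\epsilon^{L^i}\qquad(0\le i\le D+1).$$

Fix $x\in K$, and consider the symmetric compact convex set
$$\sigma=\{J_x^mG:G\in X^l,\ \|G\|_l\le1\}.$$
Its support function is $h_l$. John's theorem gives an orthonormal basis $P_1,\dots,P_D$ of $(\mathcal P_m,|\cdot|_x)$, with dual basis $\lambda_1,\dots,\lambda_D$, and numbers $w_\mu\ge0$ such that
$$w_\mu P_\mu\in\sigma,\qquad h_l(\lambda_\mu)\le\sqrt D\,w_\mu .$$
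One of the $D+1$ intervals $(\eta_{i+1},\eta_i]$ contains no $w_\mu$. Write $\eta=\eta_i$ for that $i$. Each $\mu$ then falls into one of two cases.

*Case 1: $w_\mu>\eta$.* There is $G_\mu\in X^l$ with $J_x^mG_\mu=P_\mu$ and $\|G_\mu\|_l\le1/\eta$.

*Case 2: $w_\mu\le\eta^L$.* By Lemma 3 and (ACC),
$$|\lambda_\mu F|\le e_k(\lambda_\mu)\le Ce_l(\lambda_\mu)^\kappa\le C\eta^{L\kappa}\le C\eta^{2m+1}.$$

Let $G_x=\sum(\lambda_\mu F)\,G_\mu$, summed over the indices in Case 1. Then
$$\|G_x\|_l\le C/\eta,\qquad|J_x^m(F-G_x)|_x\le C\eta^{2m+1}.$$
Put $r=r(x)=\eta^2$. On $B(x,3r)$, Taylor's theorem gives
$$|\partial^\beta(F-G_x)|\le C\eta^{2m+1}+C\eta^{-1}r^{m+1-|\beta|}\le C\eta\,r^{m-|\beta|}\qquad(|\beta|\le m).$$
Since $\eta\le\epsilon$, this is (1) with $j=m$ and $a=C\epsilon$. The function $r$ takes at most $D+1$ values, and we may take $r_*=\eta_D^2$ and $M=C/\eta_D$. Both are fixed powers of $\epsilon$, up to constants. Lemma 5 now yields (AP). ∎

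**Lemma 7.** *(AP) holds if and only if the field is regular and $I$ has ($\Omega$).*

**Proof.** Assume (AP), and write $k(m)$ for the integer it assigns to $m$. Given $F_0\in X^{k(m)}$ and $\epsilon>0$, choose successively
$$F_{i+1}\in X^{k(m+i+1)}\quad\text{with}\quad\|F_{i+1}-F_i\|_{m+i}\le2^{-i-1}\epsilon .$$
For each $j$, a tail of this sequence converges in $C^j$. The limit lies in $I$ and is within $\epsilon$ of $F_0$ in $C^m$. So the field is regular.

To get ($\Omega$) for given $l\ge m$, apply (AP) with $k(l)$ in place of $l$. Then use regularity to replace the resulting $G\in X^{k(l)}$ by a member of $I$ within $\epsilon$ of it in $C^l$.

Conversely, assume regularity and ($\Omega$). Given $m$, let $k_1\ge m$ be supplied by ($\Omega$), and let $k=k(k_1)$ be supplied by regularity. If $F\in X^k$ and $\|F\|_k\le1$, choose $F'\in I$ with $\|F-F'\|_{k_1}\le\epsilon$, and apply ($\Omega$) to $F'/2$. ∎

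Lemmas 6 and 7 prove part (A) of the Main Lemma.

## II.3. Stability

In this section the field is regular.

**Lemma 8.** *(STAB) implies that $C^\infty/I$ has (DN).*

**Proof.** Given $j$, choose $m$ with $m+1\ge\max(4j,k(j))$. Let $p,k$ be as in (STAB). We may increase $k$ so that $k\ge p$. It suffices to show, for smooth $F$ and $0<\epsilon\le1$, that
$$\|F\|_k\le1,\quad q_p(F)\le\epsilon^2\quad\Longrightarrow\quad q_j(F)\le C\epsilon^{1/2}. \tag{2}$$
Indeed, (2) gives $q_j\le Cq_p^{1/4}q_k^{3/4}$ by homogeneity.

Fix $x\in K$, and let $\lambda$ have order $\le m$ at $x$. If $|\lambda|\le1$ and $e_{m+1}(\lambda)\le\epsilon^2$, take $\nu$ from (STAB). Since $\nu$ annihilates $I$,
$$|\lambda F|\le\|\lambda-\nu\|_k^*\,\|F\|_k+\|\nu\|_p^*\,q_p(F)\le C\eps$$
where we abbreviate $\eps=\epsilon$. By homogeneity and Lemma 3, every $\lambda$ of order $\le m$ at $x$ therefore satisfies
$$|\lambda F|\le C\epsilon|\lambda|+C\epsilon^{-1}h_{m+1}(\lambda).$$
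The right side is the support function of a sum of two compact convex sets. So there is $G_x\in X^{m+1}$ with
$$\|G_x\|_{m+1}\le C/\epsilon,\qquad|J_x^m(F-G_x)|_x\le C\epsilon .$$

Put $r=\epsilon^{2/(m+1)}/16$, so that $r^{-j}\le C\epsilon^{-1/2}$. On $B(x,3r)$, for $|\beta|\le j$,
$$|\partial^\beta(F-G_x)|\le C\epsilon+C\epsilon^{-1}r^{m+1-|\beta|}\le C\epsilon\,r^{-|\beta|}\le C\epsilon^{1/2}r^{j-|\beta|}.$$
Lemma 5 gives $G\in X^{m+1}$ with $\|F-G\|_j\le C\epsilon^{1/2}$. By regularity, $G$ lies in the $C^j$-closure of $I$. This proves (2). ∎

**Lemma 9.** *If $C^\infty/I$ has (DN), then (STAB) holds.*

**Proof.** Let $q_{p_0}$ be the dominating seminorm in (DN), and put $p=k(p_0)$. Given $m$, we use (DN) with $\vartheta=\frac15$. It gives $k_0\ge\max(p,m+1)$ such that, for all $\epsilon>0$,
$$q_{m+1}\le Cq_{p_0}^{4/5}q_{k_0}^{1/5}\le C\epsilon^{-1/2}q_{p_0}+C\epsilon^2q_{k_0}. \tag{3}$$
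Put $k=p+4k_0$. Let $\lambda$ have order $\le m$ at $x\in K$, with $|\lambda|\le1$ and $e_{m+1}(\lambda)\le\epsilon^2\le1$.

*Step 1: a stable functional.* For smooth $F$ and $G\in I$,
$$|\lambda F|\le C\|F-G\|_{m+1}+\epsilon^2\|G\|_{m+1}.$$
Hence $|\lambda F|\le Cq_{m+1}(F)+\epsilon^2\|F\|_{m+1}$. By (3) and the Hahn–Banach theorem, $\lambda=v+w$ with
$$|vF|\le C\epsilon^{-1/2}q_{p_0}(F),\qquad|wF|\le C\epsilon^2\|F\|_{k_0}.$$

*Step 2: localization.* Let $\delta=\epsilon^{1/(2k_0)}/16$. Let $\chi$ be a standard cutoff at scale $\delta$, supported in $B(x,\delta)$ and equal to $1$ near $x$. Define $uF=v(\chi F)$. Then
$$|(\lambda-u)F|=|w(\chi F)|\le C\epsilon^2\delta^{-k_0}\|F\|_{k_0}\le C\epsilon\|F\|_{k_0}. \tag{4}$$

Take $\mathcal N$, $[F]$ and $\tilde F$ from Lemma 4, with $E=K\cap\bar B(x,\delta)$. The function $\chi(F-\tilde F)$ lies in $X^p$, hence in the $C^{p_0}$-closure of $I$. So $q_{p_0}(\chi F)\le\|\chi\tilde F\|_{p_0}\le C\delta^{-p}[F]$. Since $\delta^{-p}\le C\epsilon^{-1/2}$, we obtain
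$$|uF|\le C_1\epsilon^{-1}[F]. \tag{5}$$

*Step 3: reduction to boundedly many nodes.* The functional $u$ and the members of $\mathcal N$ depend only on germs along $\bar B(x,\delta)$, so they act on $\mathcal P_{k-1}$. The set $\mathcal N$ is symmetric. By (5), the restriction of $u$ to $\mathcal P_{k-1}$ lies in the closed convex hull of the restrictions of $C_1\epsilon^{-1}\mathcal N$.

Carathéodory's theorem now gives a $p$-formula $\nu$, with at most $(1+\dim\mathcal P_{k-1})\,k^\#(p,n)$ nodes, such that
$$|\nu F|\le C_1\epsilon^{-1}[F]\ \text{ for all }F,\qquad|(u-\nu)P|\le\epsilon|P|_x\ \text{ for all }P\in\mathcal P_{k-1}.$$
In particular, $\|\nu\|_p^*\le C_1/\epsilon$.

Let $\|F\|_k\le1$, and put $R=F-J_x^{k-1}F$. Cutting $R$ off outside $B(x,2\delta)$ shows that $[R]\le C\delta^{k-p}\le C\epsilon^2$. So $|uR|+|\nu R|\le C\epsilon$, and hence $\|u-\nu\|_k^*\le C\epsilon$. Together with (4), this gives $\|\lambda-\nu\|_k^*\le C\epsilon$. ∎

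The Main Lemma is proved.

## II.4. Proof of Theorem 2

The formal field of $I$ is regular, by Lemma 1. So part (A) follows from the Main Lemma and Theorem 1.

An operator as in part (B) exists exactly when $C^{(\infty)}(K)=C^\infty(K)$ and $I_K$ is complemented. By Lemma 1 and Theorem 1, this means that the value field is regular, $I_K$ has ($\Omega$), and $C^\infty(K)$ has (DN). By the Main Lemma, these three statements together are equivalent to (ACC) and (STAB) for value formulas. ∎

# Part III. Applications

## III.1. Two Tests

We return to functions on $\mathbb R^n$. The first lemma is known [FJW, Theorem 3.2], and it illustrates Theorem 2.

**Lemma 10.** *Let $A\subset\mathbb R$ be compact. Suppose that for each $k$ there is $c_k>0$ such that $A\cap[x-\delta,x+\delta]$ contains $k$ points that are $c_k\delta$-separated, for all $x\in A$ and $0<\delta\le1$. Then $A$ has the smooth extension property.*

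**Proof.** Let $|\lambda|\le1$, with $\lambda$ of order $\le m<k$ at $x$. Applying $\lambda$ to the Lagrange interpolant at these points gives a value formula $\nu$ with
$$\|\nu\|_1^*\le C\delta^{-m},\qquad\|\lambda-\nu\|_k^*\le C\delta^{k-m}.$$
Letting $\delta\to0$ shows that $e_k(\lambda)=0$, so (ACC) holds. Taking $k=2m+1$ and $\delta=\epsilon^{1/(m+1)}$ gives (STAB) with $p=1$. ∎

In the plane we use coordinates $(t,y)$. We put $\tau_j=2^{-j^2-2}$ for $j\ge1$, and fix the following smooth functions.

- $\chi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. We write $\chi_\rho(t,y)=\chi(t/\rho)\chi(y/\rho)$.
- $\zeta$ equals $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$.
- $\psi$ equals $1$ near $[1,\frac32]\times[0,\frac14]$ and is supported in $(\frac12,2)\times(-1,1)$. The functions $\psi_j(z)=\psi(4^jz)$ have disjoint supports.

**Lemma 11.** *Let $K\subset\mathbb R^2$ be compact. Suppose that for each $k\ge2$ there are $l,C$ and infinitely many $j$ for which some $x_j\in K$ has the following properties.*

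(i) *Some $G_j\in I_K$ satisfies $\partial_yG_j(x_j)=1$ and $\|G_j\|_k\le C4^{jk}$.*

(ii) *Every $G\in I_K$ satisfies $|\partial_yG(x_j)|\le C4^j\tau_j\|G\|_l$.*

*Then $I_K$ fails ($\Omega$), and $K$ lacks the smooth extension property.*

**Proof.** Using a cutoff, we may take all norms over a fixed compact neighborhood of $K$. So the argument applies both on $\mathbb R^2$ and on a torus.

Suppose ($\Omega$) holds. Use it with $m=1$, the corresponding $k$ (which we may take $\ge2$), and the $l$ of the hypothesis. Apply it to $F=G_j/(C4^{jk})$ with $\epsilon=1/(2C4^{jk})$. We get $G\in I_K$ with $\partial_yG(x_j)\ge\epsilon$ and $\|G\|_l\le C'\epsilon^{-s}$. For large $j$ this contradicts (ii), since $\tau_j$ decays faster than any power of $4^{-j}$. The last assertion follows from Theorem 1. ∎

## III.2. A Sequence of Analytic Arcs

Let $\mathcal G=\{\sqrt2+i:i=1,2,\dots\}$. For $\gamma\in\mathcal G$ and $0<\tau\le\frac18$, let
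$$\Gamma(\gamma,\tau)=\{(t,t^\gamma):\tau\le t\le\tfrac12\}.$$
In this section all functions are smooth.

**Lemma 12.** *Suppose $\|F\|_k\le1$ and $|F|\le\eta$ on $\Gamma(\gamma,\tau)$. If $\tau\le\delta\le\frac14$ and $a+b<k$, then*
$$|\partial_t^a\partial_y^bF(0)|\le C(k,\gamma)\,(\eta+\delta^k)\,\delta^{-a-\gamma b}.$$

**Proof.** The polynomial $J_0^{k-1}F$ is at most $C(\eta+\delta^k)$ in size at the points $(\delta s,\delta^\gamma s^\gamma)$, $1\le s\le2$. Since $\gamma$ is irrational, the functions $s^{a+\gamma b}$ are linearly independent on $[1,2]$. The bound on the coefficients follows. ∎

**Lemma 13.** *For each $m\ge1$ there are $k\ge2m$ and $C$, independent of $\gamma$ and $\tau$, as follows. If $\|F\|_k\le1$ and $|F|\le\eta$ on $\Gamma=\Gamma(\gamma,\tau)$, then some $\tilde F$ agrees with $F$ on $\Gamma$ and satisfies $\|\tilde F\|_m\le C\eta^{1/8}$.*

**Proof.** Take $k=8m^2$. We may assume that $\eta$ is small and positive. Put $\varphi(t)=F(t,t^\gamma)$.

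*Case 1: $\gamma\ge2m$.* The derivatives of $t^\gamma$ up to order $2m$ are bounded on $[0,\frac12]$, uniformly in $\gamma$. So $\|\varphi\|_{2m}\le C$ on $[\tau,\frac12]$. By the Landau–Kolmogorov inequality, $\|\varphi\|_m\le C\eta^{1/2}$ there. Seeley's operator [S] extends $\varphi$ to a smooth $\tilde\varphi$ on $\mathbb R$ with a comparable bound. Take $\tilde F(t,y)=\tilde\varphi(t)$.

*Case 2: $\gamma<2m$.* Only finitely many $\gamma$ occur, so constants may depend on $\gamma$. Put $\rho=\eta^{1/(8m)}$. On $[\max(\tau,\rho),\frac12]$ we have $\|\varphi\|_{2m}\le C\rho^{-2m}=C\eta^{-1/4}$. As in Case 1, $\varphi$ extends from this interval to $\tilde\varphi$ with $\|\tilde\varphi\|_m\le C\eta^{3/8}$. If $\tau\ge\rho$, we again take $\tilde F=\tilde\varphi(t)$.

Suppose $\tau<\rho$. Apply Lemma 12 with $\delta=\eta^{1/k}\ge\rho$. For $a+b<2m$ we have $a+\gamma b\le4m^2=k/2$. Hence $|\partial^\beta F(0)|\le C\eta^{1/2}$ for $|\beta|<2m$. Since $\eta^{1/2}\le\rho^{2m}$, Taylor's theorem gives $\|\chi_\rho F\|_m\le C\rho^m$. Take
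$$\tilde F=\chi_\rho F+(1-\chi(t/\rho))\,\tilde\varphi(t).$$
At points of $\Gamma$ with $t\le2\rho$ we have $y\le\rho$, so $\tilde F=F$ on $\Gamma$. Also,
$$\|\tilde F\|_m\le C\rho^m+C\rho^{-m}\eta^{3/8}\le C\eta^{1/8}. \qquad∎$$

**Proof of Theorem 3.** Let $\gamma_j=1+\sqrt2$ for even $j$. For odd $j$, let $\gamma_j$ take every value in $\mathcal G$ infinitely often. Put
$$K=\{0\}\cup\bigcup_{j\ge1}K_j,\qquad K_j=4^{-j}\big((1,0)+\Gamma(\gamma_j,\tau_j)\big).$$

*Property (DN).* Fix $m\ge1$, and let $k\ge4m$ be at least as large as in Lemma 13. Suppose $\|F\|_k\le1$ and $|F|\le\eta$ on $K$, with $\eta>0$ small. Rescaling Lemma 13 gives $\tilde F_j$, equal to $F$ on $K_j$, with $\|\tilde F_j\|_m\le C4^{jm}\eta^{1/8}$.

Choose an even $j$ with $4^{-j}$ comparable to $\eta^{1/k}$. Then $J_0^{k-1}F=O(\eta)$ on $K_j$. The set $4^jK_j$ contains the fixed arc $(1,0)+\Gamma(1+\sqrt2,\frac18)$, which lies on no algebraic curve. By the equivalence of norms on $\mathcal P_{k-1}$,
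$$|\partial^\beta F(0)|\le C\eta^{1-|\beta|/k}\le C\eta^{1/2}\qquad(|\beta|<2m).$$

With $\rho=\eta^{1/(16m)}$, put
$$\tilde F=\chi_\rho F+(1-\chi_\rho)\sum_j\psi_j\tilde F_j .$$
Only indices with $4^{-j}>\rho/2$ contribute. So $\tilde F$ is smooth, it equals $F$ on $K$, and
$$\|\tilde F\|_m\le C\rho^m+C\rho^{-m}\eta^{1/8}\le C\eta^{1/16}.$$
By homogeneity,
$$q_m(F)\le C\Big(\sup_K|F|\Big)^{1/16}q_k(F)^{15/16}. \tag{6}$$
This proves (DN).

*Equality of the two spaces.* If $F\in W^k$ vanishes on $K$, then (6) shows that its mollifications tend to $0$ in $q_m$. So the value field is regular, and $C^\infty(K)=C^{(\infty)}(K)$ by Lemma 1.

*Failure of ($\Omega$).* Given $k$, fix $\gamma\in\mathcal G$ with $\gamma>k$ and an integer $l>\gamma+1$. For each $j$ with $\gamma_j=\gamma$, let $x_j=4^{-j}(1+\tau_j,\tau_j^\gamma)$.

The smooth functions $g_j(s)=s^\gamma\zeta(s/\tau_j)$ are bounded in $C^k[-1,1]$, uniformly in $j$. So
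$$G_j=\psi_j\cdot\big(y-4^{-j}g_j(4^jt-1)\big)$$
satisfies (i) of Lemma 11.

Now let $G\in I_K$ with $\|G\|_l\le1$, and put $\hat G(z)=G(4^{-j}((1,0)+z))$. Lemma 12, with $\eta=0$ and $\delta=\tau_j$, gives $|\partial_y\hat G(0)|\le C\tau_j^{\,l-\gamma}\le C\tau_j$. The same bound follows at $(\tau_j,\tau_j^\gamma)$. This is (ii), and Lemma 11 completes the proof. ∎

## III.3. Unions

**Proof of Theorem 4 in the plane.** Let $k_j$ take every integer value $\ge2$ infinitely often. Put
$$K'=\{0\}\cup\bigcup_j4^{-j}\big([1,\tfrac54]\times\{0\}\big),\qquad K''=\{0\}\cup\bigcup_j4^{-j}\big([\tfrac54+\tau_j,\tfrac32]\times\{\tau_j^{k_j}\}\big).$$
The set $K'$ lies on the $t$-axis. The set $K''$ lies on the graph of the smooth function $\sum_j4^{-j}\tau_j^{k_j}\psi(4^jt,0)$. The projection of each to the $t$-axis satisfies the hypothesis of Lemma 10. Extending in $t$, and then constantly in $y$, shows that both sets have the smooth extension property.

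We apply Lemma 11 to $K'\cup K''$. Given $k$, take $l=k+1$, consider the $j$ with $k_j=k$, and let $x_j=4^{-j}(\frac54,0)$. The function
$$G_j=\psi_j\cdot\Big(y-4^{-j}\tau_j^k\,\zeta\big((4^jt-\tfrac54)/\tau_j\big)\Big)$$
satisfies (i).

Let $G$ vanish on $K'\cup K''$, with $\|G\|_l\le1$, and put $\hat G(z)=G(4^{-j}z)$. Then $\hat G(\frac54,0)=0$. Since $\hat G(\cdot,\tau_j^k)$ vanishes on $[\frac54+\tau_j,\frac32]$, Taylor's theorem gives $|\hat G(\frac54,\tau_j^k)|\le C\tau_j^{k+1}$. Therefore $|\partial_y\hat G(\frac54,0)|\le C\tau_j$, which is (ii). ∎

**Proof of Theorem 4 on the line.** Let $K,L\subset\mathbb R$ have the smooth extension property, and let $E=K\cup L$. We may assume that $E$ has diameter at most $1$. Since $I_E$ has ($\Omega$) [FJW, Theorem 2.1], it suffices to prove (DN) for $C^\infty(E)$.

For compact $A\subset\mathbb R$, let $|F|_{m,A}$ be the supremum of the absolute values of the divided differences of $F$ on $A$ of order $\le m$. These norms define the topology of $C^\infty(A)$ [FJW, Section 4.1]. Choose $p$ so that $|\cdot|_{p,K}$ and $|\cdot|_{p,L}$ are dominating.

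Fix $m>2p+1$, and let $k$ be large. Suppose $\|F\|_k\le1$ and $|F|_{2p+1,E}\le\eta$, with $\eta>0$ small. Put $\rho=\eta^{1/(4m)}$.

*Claim.* If an interval $J$ of length at most $\rho$ contains $p+2$ points of $K$, then $|F^{(i)}|\le C\eta^{1/2}$ on $J$ for $i\le m$. The same holds with $L$ in place of $K$.

If $K$ is finite, there is no such $J$ for small $\eta$. Otherwise fix $x\in K\cap J$. Let $d_\nu$ be the infimum of the $r$ for which $[x-r,x+r]$ contains $\nu+1$ points of $K$. Then $d_{p+1}\le\rho$. We first find $j\ge3m$, independent of $x$ and $\eta$, such that
$$\prod_{\nu=m}^{j}\max(d_\nu,\rho)\le C\rho^{2m}=C\eta^{1/2}. \tag{7}$$

If $x$ is not isolated in $K$, then all $d_\nu$ vanish and (7) is clear. If $x$ is isolated, the indicator $g$ of $\{x\}$ lies in $C^\infty(K)$, and $|g|_{i,K}=(d_1\cdots d_i)^{-1}$. Applying (DN) to $|g|_{p+1,K}$ with $\vartheta=1/(3m)$ gives, for a suitable $j$,
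$$d_{p+1}\cdots d_j\le Cd_{p+1}^{3m}.$$
Write $\rho=d_{p+1}^{\,u}$ with $0<u\le1$. For $\nu>p$ we have $\max(d_\nu,\rho)\le d_\nu^{\,u}$, so
$$\prod_{\nu=p+1}^j\max(d_\nu,\rho)\le C\rho^{3m}.$$
Each factor is at least $\rho$. Discarding fewer than $m$ of them gives (7).

Choose distinct $y_0,\dots,y_j\in K$ with $|y_\nu-x|\le d_\nu+\rho$. Differentiating Newton's interpolation formula at these nodes gives, on $J$ and for $i\le m$,
$$|F^{(i)}|\le C|F|_{j,K}+C\|F\|_{j+m+1}\prod_{\nu=m}^j\max(d_\nu,\rho).$$
For $k$ large, (DN) for $K$ gives $|F|_{j,K}\le C\eta^{1/2}$. With (7), this proves the Claim.

Now consider a divided difference on $E$ of order $i$, with $2p+2\le i\le m$. If its nodes span at most $\rho$, then $p+2$ of them lie in $K$ or $p+2$ lie in $L$. The Claim then bounds it by $C\eta^{1/2}$. If its nodes span more than $\rho$, it is at most $2\rho^{-1}|F|_{i-1,E}$. By induction on $i$,
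$$|F|_{m,E}\le C\rho^{-m}\eta^{1/2}=C\eta^{1/4}.$$
This is (DN) for $C^\infty(E)$, with dominating norm $|\cdot|_{2p+1,E}$. ∎

## III.4. Values Do Not Suffice

**Proof of Theorem 5.** Let $A$ be the middle-thirds Cantor set. For a gap $\omega$ of $A$, let $t_\omega$ be its midpoint, and define $j(\omega)$ by $3^{-j(\omega)}<t_\omega<3^{1-j(\omega)}$. If $|\omega|=3^{-i}$, put
$$s_\omega=e^{-1/|\omega|},\qquad\phi_\omega=\begin{cases}|\omega|^{j(\omega)}&i\text{ even},\\0&i\text{ odd}.\end{cases}$$
In coordinates $(t,y,z)$, let $K$ consist of the segment $[0,1]\times\{(0,0)\}$ and the points
$$p_\omega=(t_\omega,\ s_\omega,\ s_\omega\phi_\omega).$$
Let $\chi_\omega$ be a standard bump at scale $|\omega|$, supported in $\omega$ and equal to $1$ at $t_\omega$. For smooth $F$, write
$$a(t)=\partial_yF(t,0,0),\qquad b(t)=\partial_zF(t,0,0).$$

*If $F\in I_K$, then $a$ and $b$ vanish on $A$.* Indeed,
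$$|a(t_\omega)+\phi_\omega b(t_\omega)|\le C_Fs_\omega .$$
For each $x\in A$ and each $i$, some gap of length $3^{-i}$ has its midpoint at distance comparable to $3^{-i}$ from $x$. The odd values of $i$ show that $a$ is flat at $x$. If $x\ne0$, then $j(\omega)$ is bounded near $x$, and the even values of $i$ show that $b$ is flat at $x$. By continuity, $b(0)=0$ as well.

*An extension operator.* Lemma 10 provides extension operators $T_0$ for $[0,1]$ and $T_A$ for $A$. Put
$$F_0=T_0\big(F(\cdot,0,0)|_{[0,1]}\big)(t)+y\,T_A(a|_A)(t)+z\,T_A(b|_A)(t),\qquad c_\omega=\frac{(F-F_0)(p_\omega)}{s_\omega}.$$
By the previous paragraph, $F_0$ and the $c_\omega$ depend only on $F|_K$.

The function $F-F_0$ vanishes on the segment. Its $y$- and $z$-derivatives along the axis vanish on the perfect set $A$, and so are flat there. Hence, for each $N$, the numbers $|c_\omega|\,|\omega|^{-N}$ are bounded by a continuous seminorm of $F$. It follows that
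$$F\mapsto F_0+y\sum_\omega c_\omega\chi_\omega(t)$$
is a continuous linear map into $C^\infty(\mathbb R^3)$. Its value agrees with $F$ on $K$ and depends only on $F|_K$. So $K$ has the smooth extension property.

*The two spaces differ.* Given $k\ge2$, the function $g=\sum_{j(\omega)\ge k}\phi_\omega\chi_\omega$ lies in $C^{k-1,1}$. Multiply $z-yg(t)$ by a smooth cutoff that equals $1$ near the origin and is supported in $\{t<3^{1-k}\}$. The product lies in $C^{k-1,1}$, vanishes on $K$, and has $z$-derivative $1$ at the origin. It is not a $C^1$-limit of members of $I_K$, since these have $b(0)=0$. So the value field is not regular, and Lemma 1 gives $C^\infty(K)\ne C^{(\infty)}(K)$. ∎
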